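\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\pe}{\mathrel{{+}{=}}}
\newcommand{\me}{\mathrel{{-}{=}}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\sB}{\mathsf B}
\DeclareMathOperator{\dig}{dig}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Optimal Logarithmic Improvements on Products]{Product Manifolds with Only Logarithmic Improvements of Weyl Remainder and Spectral Cluster Estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}
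\keywords{Weyl formula, spectral clusters, product manifolds, Ehrenfest time}
\subjclass[2020]{58J50, 35P20}

\begin{abstract}
Canzani and Galkowski proved that the Weyl remainder of every $d$-dimensional product manifold is $O(\la^{d-1}/\log\la)$. We show that the power of the logarithm is optimal. There is a smooth compact manifold $X$ such that no Cartesian power of $X$ has remainder $O(\la^{d-1}(\log\la)^{-\sigma})$ for any $\sigma>1$. The same example shows that the power of the logarithm in their spectral cluster estimates is optimal. In particular, the power improvement conjectured by Iosevich and Wyman fails, for any number of factors.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact Riemannian manifold of dimension $d$, without boundary, and let $N(M,\la)$ count the eigenvalues of $P=\sqrt{-\Delta}$ which are at most $\la$. The Weyl remainder estimate
\begin{equation}\label{weyl}
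N(M,\la)=(2\pi)^{-d}\omega_d\,(\mathrm{Vol}\,M)\,\la^d+O(\e(\la)\la^{d-1}),
\end{equation}
where $\omega_d$ is the volume of the unit ball, and the spectral cluster estimate
\begin{equation}\label{cluster}
\bigl\|\1_{[\la-\e(\la),\la+\e(\la)]}(P)\bigr\|_{L^2\to L^q}\lesssim\sqrt{\e(\la)}\,\la^{d(\frac12-\frac1q)-\frac12},\qquad q\ge q_c=\tfrac{2(d+1)}{d-1},
\end{equation}
always hold with $\e(\la)=1$; see \cite{Ho,So}. On the round sphere nothing better is true.

On a product of two or more manifolds one can do better. Iosevich and Wyman \cite{IW} obtained a remainder $o(\la^{d-1})$ for all products, and a power improvement for products of spheres. Wang \cite{Wa} extended the latter to Zoll factors. Huang, Sogge and Taylor \cite{HST} showed that improvements for one factor pass to the product. Canzani and Galkowski \cite{CG1,CG2} proved that on every product \eqref{weyl}, and \eqref{cluster} for $q>q_c$, hold with $\e(\la)=1/\log\la$. Zhang \cite{Zh} recently found the sharp bounds for windows of this width when $q\le q_c$.

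The logarithm comes from the Ehrenfest time, and it was not expected to be the truth. Iosevich and Wyman conjectured that \eqref{weyl} holds on every product with $\e(\la)=\la^{-\delta}$, and suggested $\delta=1$ for five or more factors. The closing remark of \cite{HST} raises the more modest question of whether a third factor gives anything beyond the logarithmic gain. Our main result is that, in general, no number of factors raises the power of the logarithm.

\begin{theorem}\label{main}
There is an integer $d_0$ such that every compact manifold $X$ of dimension $d_X\ge d_0$ has a $C^\infty$ metric with the following property. If $k\ge1$, $\sigma>1$ and $\e(\la)=(\log\la)^{-\sigma}$, then on the Riemannian product $M=X^k$ the estimate \eqref{weyl} is false, and \eqref{cluster} is false for every $q\in[q_c,\infty]$.
\end{theorem}

Both assertions come from a more precise statement about the eigenvalues.

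\begin{theorem}\label{count}
Let $d_X\ge d_0$ and let $\omega(\la)$ increase to infinity. Then $X$ has a $C^\infty$ metric such that for each $k\ge1$, with $d=kd_X$, there are $\la_j\to\infty$ and $\delta_j\to0$ satisfying
$$
\delta_j\ge\frac1{\log\la_j\,(\log\log\la_j)^{\omega(\la_j)}},\qquad
\frac{N(X^k,\la_j+\delta_j)-N(X^k,\la_j)}{\delta_j\,\la_j^{d-1}}\to\infty.
$$
\end{theorem}

The squares of the frequencies add on a product. We therefore want many frequencies $\mu\approx\la$ of $X$ whose squares lie near an arithmetic progression. An open set of closed geodesics does not give this, since the phase gained along it is linear in $\mu$. We shall instead make waves return after a time $(\log\la)^{1+o(1)}$ with a phase which is quadratic in $\mu$.

The nonlinearity comes from diffraction. Conjugating a weak perturbation by about $\log\la$ iterates of the baker's map produces a grating, which deflects a wave by an amount proportional to $1/\mu$. We then let the geodesic flow compute the reciprocal of this deflection and convert it to a phase. The computation must start from arbitrary data and restore them, and it must run in nearly linear time.

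The paper is organized as follows. In \S2 we reduce both theorems to a statement about $X$ alone. In \S3 we construct metrics with prescribed Poincar\'e maps, and in \S4 we produce the quadratic phase. These are combined in \S5. Some remarks are collected in \S6. Throughout, $e(t)=e^{2\pi it}$.

\section{Quadratic clustering and its applications}

We shall prove the following.

\begin{proposition}\label{key}
Let $X$ and $\omega$ be as in Theorem~\ref{count}. There is a metric on $X$ such that, for each large $j$, there are real numbers $\la,\tau\ge j$, $A\ge1$, $J_0$ and $\theta$ with
\begin{equation}\label{sizes}
J_0\ge jA^j,\qquad J_0\tau\le\log\la\,(\log\log\la)^{\omega(\la)},
\end{equation}
for which at least $\la^{d_X}/A$ eigenvalues $\mu\in(\la,2\la]$ of $\sqrt{-\Delta_X}$ satisfy
\begin{equation}\label{quad}
\dist(\tau\mu^2/\la,\ \theta+\Z)\le1/J_0.
\end{equation}
\end{proposition}

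Let us first deduce the theorems. The $k$-tuples of these eigenvalues give at least $\la^d/A^k$ eigenvalues $\mu\in(\la,2\sqrt k\la]$ on $X^k$ with $\dist(\tau\mu^2/\la,k\theta+\Z)\le k/J_0$. They are covered by $O_k(\tau\la)$ intervals $(\la',\la'+\delta_j]$, where $\la'\ge\la$ and $\delta_j=(J_0\tau)^{-1}$. If $j\ge k$, one of these intervals contains at least
$$c_k\la^{d-1}/(A^k\tau)\ge c_k\,j\,\delta_j\la^{d-1}$$
eigenvalues. This proves Theorem~\ref{count}.

For Theorem~\ref{main}, take $\omega=\log\log\log\la$, so that $\delta_j\ge(\log\la_j)^{-1-o(1)}$. Each of \eqref{weyl} and \eqref{cluster} implies that $[\la-\e(\la),\la+\e(\la)]$ contains $O(\e(\la)\la^{d-1})$ eigenvalues. For \eqref{cluster}, one passes to $q=\infty$ by Bernstein's inequality and integrates the kernel of the projection over the diagonal. Since $\e(\la_j)\le\delta_j$ for large $j$, the interval $(\la_j,\la_j+\delta_j]$ would then contain $O(\delta_j\la_j^{d-1})$ eigenvalues. This contradicts Theorem~\ref{count}.

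\section{Poincar\'e maps and quasimodes}

We call each pair $(x_i,\xi_i)$ of coordinates on $\R^{2p}$ a \emph{register}. A \emph{monomial} is a function $K=f_1(\zeta_1)\cdots f_k(\zeta_k)$, where the factors $f_i$ are smooth and real and the $\zeta_i$ are coordinates from distinct registers. We write $\exp K$ for the time one map of $\dot x=\partial_\xi K$, $\dot\xi=-\partial_xK$.

On the two-sphere, Clarke \cite{Cl} has realized all symplectic maps of a disc near the identity as Poincar\'e maps. We need many degrees of freedom but only special maps, and these can be realized explicitly.

\begin{proposition}\label{geom}
Fix $m$ lists, each of between two and six coordinates from distinct registers among the first $p-6$. There is an $L>0$ with the following property. Let $K_1,\dots,K_m$ be monomials in these lists whose factors vanish at $0$. Then every compact manifold $X$ of dimension $p+1$ has a metric with a simple closed geodesic of length $L$ whose Poincar\'e map, in suitable symplectic coordinates, equals $\exp K_m\circ\dots\circ\exp K_1$ near $0$.
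\end{proposition}

\begin{proof}
In this proof $F$ denotes an arbitrary smooth germ with $F(0)=F'(0)=0$.

\emph{Wells.} Let $c\in\R$ and $E_*>0$, and let $t_\pm$ be large. There is a potential $V(u)$, equal to $cu$ near $0$, whose orbit of energy $E_*$ has simple turning points and spends time $t_\pm$ in $\pm u>0$ during each period. One adjusts $t_\pm$ by inserting flat stretches. If $c=0$ we take $V\ge0$. The period is the derivative of the action $I(E)=\oint\sqrt{2(E-V)}\,du$.

We can add any $F(E-E_*)$ to $I(E)$, for $E$ near $E_*$, by changing $V$ near one turning point. Indeed, write $du=W(V)\,dV$ there. Adding $W_1$ to $W$ adds $c_1\mathcal I^{3/2}W_1$ to $I$, where $c_1>0$ and $\mathcal I^a$ is the Abel integral of order $a$. Let $G$ be $F(E-E_*)$, cut off smoothly to $|E-E_*|\le\delta$. Then $G''$ is bounded uniformly in $\delta$. Hence $W_1=c_1^{-1}\mathcal I^{1/2}G''$ is $O(\sqrt\delta)$ on that interval, and $W+W_1>0$ there for small $\delta$. The times $t_\pm$ do not change.

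\emph{Loops.} On $T^*\R^{1+p}$, with $y=(y_0,y')$ and $\eta=(\eta_0,\eta')$, consider $H=\frac12|\eta|^2+y_0$. Take as base point $y=0$, $\eta=\eta^*=(1,v)$, where $v=(1,\dots,1)$, and let $E$ be its energy. The conserved quantities
$$x=y'+\eta_0\eta'-v,\qquad\xi=\eta'-v$$
are symplectic coordinates on the nearby trajectories of energy $E$. For a unit vector $\mathbf e$ let $H_{\mathbf e}=\frac12(\mathbf e\cdot\eta)^2+\mathbf e_0\,(\mathbf e\cdot y)$. If $\mathbf e$ is parallel to $(1,a)$, then on $H=E$
\begin{equation}\label{tilt}
(1+|a|^2)H_{\mathbf e}=E+a\cdot(x+v)+\tfrac12(a\cdot\eta')^2-\tfrac12|\eta'|^2.
\end{equation}

For a loop of the first kind, let $\mathbf e$ be neither parallel nor orthogonal to $\eta^*$. Complete it to an orthonormal frame $\{\mathbf e^i\}$ with all $\mathbf e^i\cdot\eta^*\ne0$. In $H=\sum H_{\mathbf e^i}$ replace each linear potential by a well, with action $I_i$. Choose a common period $\tau$ at the base point, and distinct times $t_+$. The base trajectory then returns to the base point, and its velocity never vanishes. One oscillation delays the $i$th coordinate by $I_i'(H_{\mathbf e^i})$, so the loop acts on $(x,\xi)$ by $\exp(-\sum I_i(H_{\mathbf e^i}))$. Since $\tau H$ acts trivially, we can choose the wells so that this map is
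\begin{equation}\label{first}
\exp F(H_{\mathbf e}-H_{\mathbf e}^*),
\end{equation}
where $H_{\mathbf e}^*$ is the value at the base point.

For a loop of the second kind, replace the potential $y_0$ by a well whose period is a constant $\tau$ near the base energy. Also add $\eta_2^2V(y_1)$ to $H$, where $V\ge0$ is a well which vanishes near $0$ and has action $I(t^2/2)=a_0+\tau t-F(t-1)$ for $t$ near $1$. The variables still separate. The sum of the two actions, as a function of the incoming $\eta'$, is
$$\mathcal A=\mathrm{const}-\tfrac\tau2|\eta'|^2+a_0\eta_2+\tau\eta_1-\eta_2F(\eta_1/\eta_2-1),$$
and one oscillation acts by $\exp(-\mathcal A)$. The base trajectory returns to the base point up to a translation in $y_2,\dots,y_p$, which is a symmetry of $H$. After removing this translation we obtain the map
\begin{equation}\label{second}
\exp\bigl(\eta_2F(\eta_1/\eta_2-1)+\tfrac\tau2|\xi|^2\bigr).
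\end{equation}

Given finitely many loops, pull back their Hamiltonians to thin tubes around the base curves and glue the tubes end to end. This gives a Hamiltonian of the form kinetic plus potential energy on $S^1\times B^p$. The kinetic energy is positive along the core. By the Maupertuis principle, the trajectories of energy $E$ are geodesics of the Jacobi metric, and the Poincar\'e map is the composition of the loop maps. The length $\oint\eta\cdot dy$ of the core does not depend on the germs $F$, because $F(0)=F'(0)=0$. We embed the tube in a ball of $X$ and extend the metric.

\emph{Generation.} It remains to write each $\exp K_i$ as a composition of maps \eqref{first} and \eqref{second} in which only the germs $F$ depend on the factors of $K_i$. Taking $\mathbf e_0=0$ in \eqref{first} gives $\exp F(a\cdot\xi)$ for generic $a$. Hence we get $\exp C(\xi)$ for every polynomial $C$ with $dC(0)=0$. Conjugation by a suitable cubic $C$ removes the terms involving $\xi$ from \eqref{tilt}, so we also get $\exp F(a\cdot x)$ for generic $a$. Quadratic $F$ now generate the linear symplectic group. Thus we have $\exp F(l)$ for every linear form $l$, and the maps of all polynomials in commuting coordinates with no linear terms.

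From \eqref{second} and a linear conjugation we next obtain $\exp(\eta_2F(\xi_1/\eta_2))$, where $\eta_2=1+\xi_2$. The map
$$\exp(\xi_1^2/2\eta_2)\circ\exp(\eta_2x_1^2/2)\circ\exp(\xi_1^2/2\eta_2)$$
preserves $\eta_2$ and sends $(x_1,\xi_1/\eta_2)$ to $(\xi_1/\eta_2,-x_1)$. Conjugating by it gives $\exp(\eta_2F(x_1))$. Therefore we have $\exp(\xi_2f(x_1))$ whenever $f(0)=0$, and likewise for any two coordinates from distinct registers.

Finally, let $K=\prod_{i\le k}f_i(\zeta_i)$, and let $u_1,\dots,u_k$ be positions in the last six registers. Conjugating $\exp(\pm u_1\cdots u_k)$ by the shifts $u_i\mapsto u_i+f_i(\zeta_i)$ gives the commuting maps $\exp(\pm\prod(u_i+\epsilon_if_i(\zeta_i)))$, $\epsilon\in\{0,1\}^k$. With alternating signs their composition is $\exp K$.
\end{proof}

A monomial depends only on commuting coordinates. So $e^{-i\hat K/h}$, with $\hat\xi=hD_x$, is a multiplication operator after a partial Fourier transform. For the metric just constructed, set
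$$M_h=e^{-i\hat K_m/h}\cdots e^{-i\hat K_1/h},\qquad h=1/\mu.$$
The next lemma is a leading order form of the monodromy construction of Sj\"ostrand and Zworski \cite{SZ}.

\begin{lemma}\label{quasi}
There are $\chi\in C_0^\infty(\R^{2p})$ equal to $1$ near $0$, a unimodular constant $c_0$, and linear maps $E_\mu:L^2(\R^p)\to L^2(X)$ such that, with $\cM=c_0e^{iL\mu}M_h$ and $\mu$ large,
\begin{align*}
\|v\|&\lesssim\|E_\mu v\|+\|(1-\chi^w)v\|,\\
\mu^{-1}\|(\Delta+\mu^2)E_\mu v\|&\lesssim\|(1-\cM)v\|+\|(1-\chi^w)v\|+h\|v\|.
\end{align*}
\end{lemma}

\begin{proof}
We use the principal symbol calculus of semiclassical Fourier integral operators; see \cite[Chapter 8]{GS}. Let $\Phi_t$ be the geodesic flow, $\iota(z)\in S^*X$ the parametrization of the Poincar\'e section, and $r(z)$ the return time. The points $(\Phi_t\iota(z),z)$ form an immersed canonical relation with a simply connected parameter domain. Let $E[a]$ be an associated operator with principal symbol $a(t,z)|dt\,dz|^{1/2}$, normalized to be $O(1)$ on $L^2$. Its phase and Maslov factor are continued from $(t,z)=0$. The principal symbol of $\mathcal P=-\frac12(h^2\Delta+1)$ vanishes on the relation, and its subprincipal symbol is zero. Hence
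$$\mathcal PE[a]=-ihE[\partial_ta]+O(h^2).$$

Let $\vartheta$ increase from $0$ to $1$ in a short interval about $0$, and let $\chi$ have small support. Put $E_\mu=E[\chi(z)(\vartheta(t)-\vartheta(t-r(z)))]$ and $E'=E[\tilde\chi(z)\vartheta'(t)]$, where $\tilde\chi=1$ on a larger neighborhood of $0$. The first term of $\partial_ta$ contributes $E'\chi^w+O(h)$.

Each factor of $M_h$ has a constant unimodular symbol and a phase which vanishes at the fixed point $0$. Also, the Poincar\'e map and the substitution $t\mapsto t+r(z)$ preserve $|dt\,dz|$. So $E[\chi\,\vartheta'(t-r)]$ and $E'M_h\chi^w$ have the same canonical relation and, up to a constant Maslov factor $c_0$, the same symbol. Their phases differ by the action $L$ of the closed geodesic. Thus
$$\mathcal PE_\mu=-ihE'(1-\cM)\chi^w+O(h^2),$$
which gives the second estimate. If $\phi$ is a cutoff near the midpoint of the geodesic, then $(\phi E_\mu)^*\phi E_\mu$ is a pseudodifferential operator with principal symbol at least $c\chi^2$. This gives the first.
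\end{proof}

\section{Producing a quadratic phase}

Fix integers $r\ge2$ and $\Gamma$, with $\Gamma$ larger than an absolute constant. Let $n$ be an integer which is large in terms of $r$ and $\Gamma$. Set $\La=\log n$, and let $\gamma=2^{-g}$ be the power of two in $(\La^{-\Gamma}/2,\La^{-\Gamma}]$. The frequency will be
$$\nu=2^nw,\qquad|w-1|\le\La^{-2},\qquad s=1/w.$$
The letter $C$ denotes absolute constants; in particular they do not depend on $r$ or $\Gamma$. A quantity is \emph{negligible} if it is $O(2^{-cn})$ for some $c>0$.

\subsection{Programs}
Let $\hat\xi=(2\pi i\nu)^{-1}\partial_x$. The \emph{gate} of a monomial $K$ is $[K]=e(-\nu\hat K)$. For instance, $[f(x_i)\xi_j]$ transports functions by the map $x_j\mapsto x_j+f(x_i)$. We abbreviate this to $x_j\pe f(x_i)$. Let $\psi_z$ be the normalized Gaussian coherent state at $z\in\R^{2p}$.

\begin{lemma}\label{local}
Let $z_i=\exp K_i(z_{i-1})$ for $i\le m\le\La^{O(1)}$. Suppose that $K_i$ has $C^2$ norm $\La^{O(1)}$ on the unit ball about $z_{i-1}$. Then $[K_m]\cdots[K_1]\psi_{z_0}$ differs negligibly from a unit vector $\psi$ with $\|(\hat z-z_m)\psi\|\le\nu^{-1/3}$. It changes negligibly if each $K_i$ is replaced by a function of the same coordinates which agrees with it within distance $1/10$ of $z_{i-1}$.
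\end{lemma}

\begin{proof}
Cut off the $K_i$ in the coordinates on which they depend, so that the $C^2$ bounds hold globally. We have exactly $[K]^*\hat z[K]=\hat z+H_K(\hat z)$, where the Hamilton field $H_K$ is a function of commuting coordinates. So each gate multiplies $\|(\hat z-z_i)\psi\|$ by at most $\La^{O(1)}$, and this quantity stays below $\nu^{-1/2+o(1)}$. By Chebyshev's inequality, undoing the cutoffs or making the stated replacements costs a negligible amount per gate.
\end{proof}

For $E\subset\R^{2p}$ let $\Pi_E=\nu^p\int_E\langle\,\cdot\,,\psi_z\rangle\psi_z\,dz$. Then $0\le\Pi_E\le1$ and $\tr\Pi_E=\nu^p|E|$. For $\psi$ as in the lemma, $\langle(1-\Pi_E)\psi,\psi\rangle$ is negligible if $\dist(z_m,E^c)\ge\nu^{-1/4}$. Put $\cC_\delta=[-\delta,1+\delta]^{2p}$, $\Pi=\Pi_{\cC_0}$, and
$$\|A\|_*=\nu^{-p/2}\|A\Pi\|_{HS},\qquad\cL(V)=\nu^{-p/2}\|V\Pi-\Pi V\|_{HS}.$$
The quantity $\cL$ is subadditive on products of unitary operators. For unitary $V$ the definitions give
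\begin{gather}
\|A\|_*^2\le\int_{\cC_0}\|A\psi_z\|^2dz,\qquad
\cL(V)^2\le2\int_{\cC_0}\langle(1-\Pi)V\psi_z,V\psi_z\rangle\,dz,\label{hs}\\
\|AV\|_*\le\|A\|_*+\|A\|\,\cL(V).\label{chain}
\end{gather}

A \emph{step} is a product of at most $\La^2$ gates whose monomials are independent of $w$ and have at most three factors. We require the factors to have $C^r$ norm at most $\La^5$ on $[-2\La^2,2\La^2]$. Outside a subset of $\cC_1$ of measure $O(n^{-100})$, we require the orbits starting in $\cC_1$ to stay in $[-\La^2,\La^2]^{2p}$, and the resulting map to be of one of two types:
\begin{itemize}
\item \emph{conservative}: it sends $\cC_\delta$ into itself for all $\delta\in[0,1]$;
\item \emph{small}: it moves points by at most $C\gamma$.
\end{itemize}
By \eqref{hs} and Lemma~\ref{local}, $\cL$ is $O(n^{-50})$ for the first type and $O(\sqrt\gamma)$ for the second.

A \emph{block} is a small step, or a power $G^m$ of a conservative step with $m\le n$. A \emph{program} is a product of at most $\La^C$ blocks. A program $V$ \emph{implements} a unitary operator $W$ if $\|V-W\|_*\le\La^C\sqrt\gamma$ for all $w$ under consideration. By \eqref{chain} and telescoping, a product of $\La^C$ implemented operators is implemented, with a larger $C$. The inverses of the steps used below are steps, so inverses are implemented too.

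Let $m_1$ be the power of two in $(4\La,8\La]$, and define
$$\cG=\bigl\{x:\ \gamma^{-2}x_1,\ \gamma^{-2}x_2\in[\tfrac14,\tfrac34]+m_1\Z\bigr\}.$$
This set is $1$-periodic and has density at least $\La^{-3}$. The goal of this section is the following.

\begin{proposition}\label{chirp}
There is an absolute constant $p_0$ such that the following holds. Let $\e\in[\gamma,\La^{-2}]$ and $D\in[1,n/(16\e)]$ be powers of two. Then there is a program $V$ on $p_0$ registers such that
$$\bigl\|\bigl(V-e(D2^n(w-1)^2)\bigr)\1_{\cG}\bigr\|_*\le\La^C\sqrt\gamma\qquad\text{whenever }|w-1|\le\e.$$
\end{proposition}

\subsection{Thresholds and the baker's map}
We first make sharp cuts out of smooth gates. Let $l=0$ be a line meeting the disc $|z|\le100$ in one register, where $l$ is affine and $|\nabla l|=1$. Let $\sigma$ be smooth, odd, nondecreasing and eventually constant, with $\sigma(t)=t$ for $|t|\le10^4$. The map $x\pe\sigma(\xi)$, $\xi\pe\sigma(x)$ is given by two gates. Its linear part is hyperbolic, with unstable direction in the positive quadrant.

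Move the line $l=0$ to the stable line by a rigid motion, and iterate this map $C\La$ times. Call the resulting product of gates $\Phi$. A point with $|z|\le100$ and $\pm l(z)\ge n^{-100}$ evolves linearly until $\pm x,\pm\xi\ge1$, and it then stays in that quadrant. Its orbit has size $O(\La)$. Let $\beta$ be smooth, equal to $0$ on $x\le-\frac12$ and to $1$ on $x\ge\frac12$. By Lemma~\ref{local}, along such orbits
$$\Phi^{-1}[c\,\beta(x)]\Phi\quad\text{acts as}\quad[c\,\1_{l>0}],$$
up to negligible errors. Here $c$ is a constant, or a constant multiple of the momentum $\xi_j$ of another register.

This has two consequences. First, the sequence $x_j\pe\1_{l>0}$, $[c\,l\,x_j]$, $x_j\me\1_{l>0}$, $[-c\,l\,x_j]$ acts as $[c\,l_+]$ when $l$ depends on $x$ alone or on $\xi$ alone. Second, we can apply a product of gates \emph{conditionally} on an intersection of boundedly many half planes which it preserves. To do so, add $10\cdot\1_{l>0}$ to the position $u$ of a flag register for each half plane. Multiply each monomial by a smooth function of $u$ which is $1$ if all these additions took place and $0$ otherwise. Afterwards undo the additions. This adds one factor to each monomial.

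Let $\mathsf D$ be a product of four quadratic gates with classical map $(x,\xi)\mapsto(2x,\xi/2)$. Let $\sB$ be the product
$$[-(\xi-\tfrac12)_+]\,[-\tfrac12(x-1)_+]\,\mathsf D,$$
realized as above and applied conditionally on $(x,\xi)\in(0,1)^2$. It uses two auxiliary registers, which we reserve for this purpose. Off strips of width $O(n^{-100})$, its classical map is the baker's map in the unit square and the identity elsewhere. So $\sB$ is a conservative step. It is a smooth version of the quantum baker's map of \cite{BV}.

\begin{lemma}\label{baker}
Let $\phi$ be $1$-periodic, with $|\phi'|\le\kappa$ away from its jumps. If $0\le a\le n$ and $\phi(2^ax)$ has at most $\nu^{4/5}$ jumps in $[0,1]$, then
$$\|\sB^{-a}e(\nu\phi(x))\sB^a-e(\nu\phi(2^ax))\|_*\lesssim(2^a\kappa)^{1/2}+n^{-40}.$$
\end{lemma}

\begin{proof}
In one register the kernel of $\Pi$ is bounded by $\min(\nu,|x-y|^{-1})\varrho(\frac{x+y}2)$, where $\varrho\ge0$ and the integer translates of $\varrho$ sum to $1$. So a bounded $1$-periodic function $f$ satisfies
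\begin{equation}\label{mult}
\cL(f)^2\le\nu^{-1}\int_\R\min(\nu,|t|^{-1})^2\int_0^1|f(x+t)-f(x)|^2\,dx\,dt.
\end{equation}
For $f_k=e(\nu\phi(2^kx))$ with $k\le a$, the inner integral is at most a constant times $\min(1,(2^k\kappa\nu t)^2)+\min(1,\nu^{4/5}|t|)$. Hence $\cL(f_k)\lesssim(2^k\kappa)^{1/2}+\nu^{-1/20}$.

Let $B=\mathsf D\1_{x<1/2}+[\frac12-\xi]\,[\frac12(1-x)]\,\mathsf D\1_{x>1/2}$. Then $\|B\|\le2$, and $f_kB=Bf_{k+1}$ exactly. By Lemma~\ref{local} and \eqref{hs}, $\|\sB-B\|_*\lesssim n^{-50}$. So \eqref{chain} gives
$$\|f_k\sB-\sB f_{k+1}\|_*\lesssim n^{-50}+\cL(f_{k+1}).$$
Now apply \eqref{chain} to each term of $f_0\sB^a-\sB^af_a=\sum_{k<a}\sB^k(f_k\sB-\sB f_{k+1})\sB^{a-1-k}$.
\end{proof}

Let $\dig_{a,b}(x)=2^{a-b}\lfloor2^bx\rfloor-\lfloor2^ax\rfloor$. This is the number in $[0,1)$ formed by the binary digits of $x$ in places $a+1,\dots,b$.

\begin{lemma}\label{ops}
The following \emph{operations} are implemented, where $i\ne j$.
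\begin{enumerate}
\item[(a)] $x_j\pe f(x_i)$ and $e(\nu f(x_i))$, if $\|f\|_{C^1}\le C\gamma$ and $\|f\|_{C^r}\le1$.
\item[(b)] $x_j\pe c\dig_{a,b}(x_i)$, if $|c|\le\gamma$ and $0\le a<b\le3n/4$.
\item[(c)] $e(\nu t\dig_{a,b}(x_i))$, if $|t|\le n$ and $0\le a<b\le10\La$.
\item[(d)] $\exp\bigl(iw\cos(2\pi\gamma^22^n\hat\xi_1)\bigr)$.
\end{enumerate}
Here $f$, $c$ and $t$ are independent of $w$.
\end{lemma}

\begin{proof}
The operations (a) are small steps.

For (b), take the Fourier transform in $x_j$. By the first inequality in \eqref{hs}, applied in that register, we may treat $\xi_j\in[-1,2]$ as a constant. On $[0,1)$ we have $\dig_{0,m}(x)=x-2^{-m}\{2^mx\}$. The step $[-c2^{-m}x_i\xi_j]$ differs negligibly in $\|\cdot\|_*$ from $e(\nu c\xi_j2^{-m}\{x_i\})$. Conjugate it by $\sB^m$ and multiply by $[cx_i\xi_j]$. By Lemma~\ref{baker} this implements $x_j\pe c\dig_{0,m}(x_i)$. Now take $m=b-a$, conjugate by $\sB^a$, and use the lemma again with $\kappa=0$.

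For (c), the digit in place $k$ contributes $e(\nu t2^{a-k}\1_{\{2^{k-1}x_i\}>1/2})$. This is implemented by $\sB^{1-k}G^n\sB^{k-1}$, where $G$ is the conservative step acting as $[-n^{-1}t2^{a-k}\1_{x_i>1/2}]$.

For (d), use Lemma~\ref{baker} with $\phi=2^{-n}\cos(2\pi x)/2\pi$ and $2^a=\gamma^22^n$. Then conjugate by the quarter turn of the unit square which takes $x$ to $\xi$. This turn is a conservative step.
\end{proof}

From now on we work only with products of at most $\La^C$ operations.

\subsection{A shift depending on the frequency}
The operation (d) is our grating. It is a combination of the translations of $x_1$ by $k\gamma^2s$, $k\in\Z$. The coefficients are values of Bessel functions at $w$. They decay faster than exponentially in $k$, and the one with $k=1$ is bounded away from zero. We isolate this translation by Grover's fixed point iteration \cite{Gr}.

Let $u$ be supported in $\cG$, and let $u_k$ be its translate by $k\gamma^2s$ in $x_1$. For $|k|\le\La$, the function $u_k$ is supported where $\gamma^{-2}x_1\in[k+\frac18,k+\frac78]+m_1\Z$. So for $i=0,1$ there is an operation $R_i$ of type (a) which multiplies $u_i$ by $\zeta=e(w/6)$ and fixes the other $u_k$ with $|k|\le\La$. In a product of boundedly many of these operations, the terms with $|k|>\La$ contribute $O(\gamma)\|u\|$. We may therefore compute in $\ell^2(\Z)$, with orthonormal basis $u_k$.

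Start with the operation (d) as $U$, and repeatedly replace $U$ by $UR_0U^{-1}R_1U$. If the component of $Uu_0$ orthogonal to $u_1$ has norm $\delta$, then one replacement multiplies this component by
$$(\zeta^2-\zeta+1)-(\zeta-1)^2\delta^2,$$
which has modulus $\delta^2+O(\La^{-2})$. After $O(\Gamma)$ replacements, $\delta\le\gamma$. The resulting $U$ consists of at most $\La$ operations, since $n$ is large. It translates $x_1$ by $\gamma^2s$, up to a unimodular scalar and an error $O(\gamma)$.

Now apply $x_j\me\gamma x_1$, $U$, $x_j\pe\gamma x_1$ and $U^{-1}$, in this order. The scalar cancels. On functions supported in $\cG\cap\{0\le x_1\le1\}$ the result is, up to $O(\gamma)$ in operator norm,
\begin{equation}\label{oracle}
x_j\pe\gamma^3s.
\end{equation}
We use $x_1$ for nothing else. We may thus treat \eqref{oracle} as an exact operation, at a total cost of $\La^C\gamma$.

\subsection{Arithmetic}
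All the operations which remain to be used are phases or measure preserving maps of $x$-space, so the rest of the argument is classical. We follow points $x\in\cG\cap[0,1]^p$ and allow an exceptional set of measure $\La^C\gamma$. Its indicator function has $\|\cdot\|_*\le\La^C\sqrt\gamma$. Exceptional sets at intermediate stages pull back to sets of the same measure. Each operation moves points by $O(\gamma)$, so we may assume that they stay in the cube.

A function $\alpha$ of $w$ and of some of the positions is \emph{available} if, for any further register $j$, the map $x_j\pe\alpha$ is a product of $\La^C$ operations off an exceptional set. In particular all the other positions are restored, so that repeated uses give the same value of $\alpha$. This is computation with registers of unknown content, in the sense of \cite{BC,BCKLS}. Constants of size at most $\gamma$ are available, as is $\gamma^3s$, and so are sums and differences of available functions. We need two more rules. Each uses a new position $y$.

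\smallskip
\emph{Products.} Let $\alpha_1,\dots,\alpha_k$ be available, with $\sum|\alpha_i|\le1$. Suppose that $k\le3$, or that $k\le\La^2$ and the $\alpha_i$ are equal. If $|c|\le\gamma$, then $c\alpha_1\cdots\alpha_k$ is available, and we can also multiply by $e(\nu c\alpha_1\cdots\alpha_k)$.

Indeed, $\alpha_1\cdots\alpha_k$ is the $k$th mixed difference of $y^k/k!$ under the shifts $y\pe\alpha_i$. For equal $\alpha_i$ this difference has only $k+1$ terms. The functions $c\binom kiy^k/k!$, cut off outside $[-2,3]$, are admissible in (a).

\smallskip
\emph{Rounding.} Let $\alpha$ be available and $|2^a\alpha|\le C\gamma^2$, where $a\ge0$, $b>g$ and $a+b\le3n/4$. Then some $\alpha'\in2^{-b}\Z$ with $|\alpha'-2^a\alpha|<2^{-b}$ is available.

Indeed, let $\alpha'$ be the change in $\gamma\dig_{a+g,a+b}(y)=2^{-b}\lfloor2^{a+b}y\rfloor-\gamma\lfloor2^{a+g}y\rfloor$ under $y\pe\alpha$. The last floor changes only on a set of measure $O(\gamma)$.

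\smallskip
The main task is to pass from $s$ to $1/s$. Summing a geometric series would take about $n$ operations, which is far too many.

\begin{lemma}\label{divide}
There is a function $u$ with $|u-w|\le2^{-n/(16\La)}$ such that $\gamma^2u$ is available.
\end{lemma}

\begin{proof}
Let $m=\lfloor n/\sqrt\La\rfloor$ and $a=4rm$, so that $a=o(n)$. Divide the binary digits of $x_3$ in places $m+1,\dots,2m$ into \emph{cells} of consecutive digits, each regarded as an integer. Let $f$ be any function of the cells with $|f|\le1$. Smooth it on intervals of length $2^{-3m}$ about its jumps. This changes it on a set of negligible measure, and makes $2^{-a}f$ admissible in (a).

Consider a cell $Z$ with $k$ digits, and an integer valued function $f$ of the other cells with $|f|\le2^{k-2l}$, where $l\ge n^{1/5}$. We can carry out the \emph{instruction} $Z\pe f$ by the four operations
\begin{align*}
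y&\pe2^{l-k-a}f,&Z&\pe2^{k-l}\dig_{a,a+k-l}(y),\\
y&\me2^{l-k-a}f,&Z&\me2^{k-l}\dig_{a,a+k-l}(y),
\end{align*}
read row by row. This can fail only if a carry leaves $Z$ or the indicated digits of $y$, which happens on a set of measure $O(2^{-l})$.

We construct by induction integers $U$, depending on $w$ and on the positions, with
\begin{equation}\label{approx}
|2^{-2b}U-w|\le2^{-b},
\end{equation}
together with a procedure which adds $U$ to any later cell and restores everything else. We start with $b=2$ and $U=16$. Given $b$, put
$$q=\lfloor(n/(\La b))^{1/4}\rfloor,\qquad b'=qb.$$
We stop if $q<2$, in which case $b>n/(16\La)$. Note that $n^{1/5}\le b'\le n/\La$ at every stage.

Rounding $\gamma^3s$ makes $\gamma^32^{-2b'}S$ available, where $S$ is an integer and $|S-2^{2b'}s|<1$. By the product rule with one factor, we can add $S$ to any cell. Define
$$\mathsf P(U,S)=2^{16qb'}\,u\sum_{i<4q}(1-u\tilde s)^i,\qquad u=2^{-2b}U,\quad\tilde s=2^{-2b'}S.$$
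This polynomial has degree at most $8q$ and integer coefficients of size $2^{O(qb')}$. Since $|1-u\tilde s|\le2^{1-b}\le2^{-b/2}$, summing the series gives
\begin{equation}\label{newton}
|2^{-16qb'}\mathsf P(U,S)-w|\le4\cdot2^{-2b'}.
\end{equation}

We evaluate $\mathsf P$ by a two variable form of the four call procedure of \cite{BCKLS,AFMSV}. Take new cells $X=(X_1,X_2)$ with $5b'$ digits each. Take a cell $\varphi$ whose digits in base $2^{C_1qb'}$ are regarded as the coefficients of a polynomial of degree $8q$ in two variables. Finally take a cell $Z$ with $C_2qb'$ digits. Perform, row by row,
\begin{equation}\label{four}
\begin{aligned}
X&\pe(U,S),&Z&\me\varphi(X),&X&\me(U,S),&\varphi&\pe\mathsf P(\,\cdot-X),\\
X&\pe(U,S),&Z&\pe\varphi(X),&X&\me(U,S),&\varphi&\me\mathsf P(\,\cdot-X).
\end{aligned}
\end{equation}
If $C_1$ and then $C_2$ are large, the instructions here are admissible with $l=b'$. Also, no coefficient of $\varphi$ overflows, off a set of negligible measure. The net effect is $Z\pe\mathsf P(U,S)$.

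Let $U'$ be the resulting change in $\lfloor2^{2b'-16qb'}Z\rfloor$. By \eqref{newton}, $U'$ satisfies \eqref{approx} with $b'$ in place of $b$. Off a set of negligible measure, $U'$ is also the change in the residue of this floor modulo $2^{3b'}$. To add $U'$ to a later cell, subtract the residue from it, run \eqref{four}, add the new residue, and run \eqref{four} backwards. This completes the induction.

At each stage the ratio $n/(\La b)$ is replaced by at most its $\frac78$ power. So there are $O(\log\La)$ stages. Each stage calls the preceding one eight times, so the total number of operations is $\La^C$. Each stage uses $O(q^3b')=O(n/\La)$ digits, so all the cells fit into $m$ digits. The auxiliary registers are restored after each instruction and after each addition of $S$. Hence a bounded number of them serves all the stages.

At the last stage we add $2^{-a-3b}$ times the residues to another register, using (a). Thus $2^{-a-3b}U$ is available. The rounding rule, which is exact here, makes $\gamma^22^{-2b}U$ available.
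\end{proof}

\begin{proof}[Proof of Proposition~\ref{chirp}]
Let $u$ be as in Lemma~\ref{divide}, and put $\delta=1-us$. By the product rule $\gamma^6\delta$ is available. Rounding gives an available $\delta'=\delta+O(2^{-0.7n})$. If $k=\lceil20\La\rceil$, then $\gamma\sum_{i<k}\delta'^i$ is available, and
$$u\sum_{i<k}\delta^i=w(1-\delta^k)=w+O(2^{-n}).$$
One more product shows that $\gamma^4\alpha$ is available for some $\alpha=w-1+O(2^{-0.7n})$.

We split $\alpha$ into a coarse part and a fine part. Let $b_0=\lceil5\log_2n\rceil$. Round $\gamma^2\alpha/(8\e)$ to an available $v_0\in2^{-b_0}\Z$, and put $\alpha_0=8\e\gamma^{-2}v_0$. Then $|v_0|<\gamma^2/4$, $|\alpha-\alpha_0|\le n^{-4}$, and $\gamma^4(\alpha-\alpha_0)$ is available. Round $D\gamma^{-6}(\alpha-\alpha_0)$ to an available $v_1$, with error $O(2^{-0.7n})$, and put $\alpha_1=\gamma^6v_1/D$.

With $\bar\alpha=\alpha_0+\alpha_1$, the number $D2^n(w-1-\bar\alpha)^2$ is negligible. Up to this error,
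$$D2^n(w-1)^2=2D\bar\alpha\nu-D2^n(2\bar\alpha+\bar\alpha^2).$$
Now $D2^n(2\alpha_0+\alpha_0^2)$ is an integer, and $2^n=\nu s$. So modulo $1$ the right side equals
$$16D\e\nu\gamma^{-2}v_0+\nu\Bigl(2\gamma^6v_1-\gamma^3(\gamma^3s)\,v_1\bigl(2+16\e\gamma^{-2}v_0+\gamma^6v_1/D\bigr)\Bigr).$$
The second term is a sum of phases covered by the product rule. The first is the change in $16D\e\nu\dig_{2g,b_0}(x_2)$ under $x_2\pe v_0$, since for $x\in\cG$ this shift does not change $\lfloor\gamma^{-2}x_2\rfloor$. As $16D\e\le n$, it is produced by (c). We reserve $x_2$ for this purpose.

We have used $\La^C$ operations and a bounded number of registers. Lemma~\ref{ops} now supplies the program $V$.
\end{proof}

\section{Construction of the metric}

We now prove Proposition~\ref{key}, with $d_0=p_0+11$ and $p=d_X-1$. We must run infinitely many programs inside one smooth Poincar\'e map. Realizing given dynamics by iterates of a map near the identity is a familiar idea; see \cite{Tu,BGH}. Here the loss of time has to be a power of $\La$, although a program has about $n$ steps. For this reason we use two clocks.

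Fix $j\ge2$ and take $r=j$. The integers $\Gamma$ and $n=n_j$ will be chosen last. Constants $C_j$ may depend on $j$ and $p$, but not on $\Gamma$ or $n$. Let $R=\lceil\La\rceil^C$ with $C$ large, and let $T=nR$. We write the program of Proposition~\ref{chirp} as a product of steps $V=G_T\cdots G_1$, padding it with identities, and we extend $G_t$ periodically in $t$. The bounds used below do not depend on $D$ or $\e$, which will be fixed in \S\ref{param}.

\subsection{The outer clock}
Add a clock register and a flag register. Let $\mathcal R$ be a product of three quadratic gates which rotates the clock plane by $2\pi/T$. It is metaplectic, so $\mathcal R^T=\pm1$, with a sign independent of $\nu$. Assign the sector $2\pi(t-1)/T<\arg<2\pi t/T$ to $G_t$. The sectors of one block form an intersection of two half planes.

Let $\mathcal F$ apply the step of each block once, conditionally on the corresponding intersection, and then apply $\mathcal R$. Let $\mathcal Z_1$ be the set where the clock has modulus in $[1,2]$ and lies in the middle third of the first sector, and the flag register lies in $[0,1]^2$. By Lemma~\ref{local}, up to a negligible error,
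\begin{equation}\label{outer}
\mathcal F(\mathcal R^{t-1}\psi_{z'}\otimes\psi_z)=\mathcal R^t\psi_{z'}\otimes G_t\psi_z
\end{equation}
for $z'\in\mathcal Z_1$ and for $z\in\cC_1$ outside a set of measure $O(n^{-100})$.

The product $\mathcal F$ has at most $R$ gates, and the coordinates of the orbits in \eqref{outer} are at most $R/2$ in modulus. After inserting cutoffs, we may assume that each monomial has exactly four factors, supported in $[-R,R]$ and of $C^j$ norm at most $R$.

\subsection{The inner clock}
Let $\rho\in[R^{-4}/2,R^{-4}]$. The coordinates of \S3 will be $\rho$ times those of \S4, so that
$$\nu=\rho^2\mu/2\pi,\qquad w=\mu/\la,\qquad\la=2\pi2^n\rho^{-2}.$$
We shall define several functions of one variable on $I_j=(2^{-j},2^{1-j})$. Each will have compact support there and $C^j$ norm at most $2^{-j}$. Their sums over $j$ are then smooth and vanish at $0$.

We store all the factors $f$ of $\mathcal F$ in a single function $F$. Choose points $c_f\in I_j$ at mutual distances at least $4R\rho$, and set $F(c_f+\rho t)=\rho^{j+1}f(t)$ for $|t|\le2R$. Let $\mathfrak A$ be the finite list consisting of the coordinates of our $p_0+2$ registers and all the monomials $F(\zeta_1)\cdots F(\zeta_4)$ in them. Near the orbits in \eqref{outer}, each monomial of $\mathcal F$ is a translate of a multiple of one in $\mathfrak A$. So we may replace $\mathcal F$ in \eqref{outer} by a product
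\begin{equation}\label{word}
\mathcal F'=e^{-it_m\hat A_m/h}\cdots e^{-it_1\hat A_1/h},\qquad A_i\in\mathfrak A,\quad m\le9R,\quad|t_i|\le R^{C_j}.
\end{equation}
Along these orbits $|t_iA_i|\le R^{-3}$.

Add two more registers $(y_1,\eta_1)$ and $(y_2,\eta_2)$. Write points of $I_j$ as $y=\frac32 2^{-j}+l_j\sigma$, with $l_j=2^{-j}/10$. Let $\mathsf a(\sigma)=\max(|\sigma|,2|\sigma|-1)$, and consider the piecewise linear flow
$$\dot\sigma_1=\mathsf a'(\sigma_2),\qquad\dot\sigma_2=-\mathsf a'(\sigma_1).$$
On the level $\mathsf a(\sigma_1)+\mathsf a(\sigma_2)=E\in(1,2)$, it crosses each quadrant in time $\frac{E-1}2+(2-E)+\frac{E-1}2=1$. So all these orbits have period $4$.

Let $Q$ be a large integer and $\vartheta=4/Q$. Let $\mathsf u$ be the uniform probability density on $[-\vartheta,\vartheta]$. Put $\mathsf g=\mathsf a'*\mathsf u*\phi$, where $\phi$ is an even mollifier supported in $|\sigma|\le1/100$. Let $\Psi$ be the map
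$$\sigma_1\pe\tfrac\vartheta2\mathsf g(\sigma_2),\qquad\sigma_2\me\vartheta\mathsf g(\sigma_1),\qquad\sigma_1\pe\tfrac\vartheta2\mathsf g(\sigma_2).$$
Let $\Sigma$ be the square of side $\vartheta/2$ centered at $(0.55,0.95)$.

We claim that a $\Psi$-orbit starting in $\Sigma$ agrees exactly with the flow, at times $k\vartheta$, whenever both its coordinates are at distance more than $1/40$ from $\{0,\pm1\}$. Indeed, while one coordinate crosses one of these values, the other stays away from them. So the first has a constant speed $v\in\{\pm1,\pm2\}$. Now $\mathsf u$ is the convolution of the uniform density on $[-|v|\vartheta/2,|v|\vartheta/2]$ with an even probability measure. Therefore the Riemann sum of $\mathsf g$ over the crossing equals the integral of an even mollification of $\mathsf a'$, and this equals the integral of $\mathsf a'$. The claim follows, and it gives
\begin{equation}\label{period}
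\Psi^Q=\mathrm{id}\ \text{ on }\Sigma,\qquad\Psi^k\Sigma\cap\Sigma=\emptyset\quad(0<k<Q).
\end{equation}

Choose bumps $\phi_1,\dots,\phi_m$ of integral $1$ and width comparable to $1/R$. Place them in this order in $(0.6,0.9)$, with gaps of comparable width. For $A\in\mathfrak A$ define on $I_j$
$$b_A(y)=R\,\vartheta\sum_{i:\,A_i=A}t_i\,(\phi_i*\mathsf u)(\sigma).$$
Let $\beta(y)$ equal $1/R$ for $\sigma\in[0.4,1.1]$, with support in $0<\sigma<2$. Let $k_0(y)=l_j\vartheta\,\mathsf g(\sigma)$, cut off outside $|\sigma|\le3$. If $Q=R^{C_j}$ with $C_j$ a large integer, these functions have the required $C^j$ bounds for every admissible $\rho$.

Now sum the functions $F$, $b_A$, $\beta$, $k_0$ over $j$. Apply Proposition~\ref{geom} to the monomials $b_A(y_1)\beta(y_2)A$, $A\in\mathfrak A$, followed by
$$\tfrac12k_0(y_2)\eta_1,\qquad-k_0(y_1)\eta_2,\qquad\tfrac12k_0(y_2)\eta_1.$$
This defines our metric. Note that $L$ is known before any of the functions is chosen.

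The last three gates transport $\sigma$ by $\Psi$. During one period, $\sigma_1$ crosses $(0.6,0.9)$ exactly once with $\beta\ne0$, and it does so in steps of length $\vartheta$. Also $\vartheta\sum_k(\phi_i*\mathsf u)(\sigma+k\vartheta)=1$ for every $\sigma$. So on functions supported in $\sigma\in\Sigma$ we have exactly
\begin{equation}\label{inner}
M_h^Q=I\otimes\mathcal F'.
\end{equation}

Let $\mathcal Z$ be the product of $\mathcal Z_1$, of the set where $\sigma$ is in the middle third of $\Sigma$ and $\eta\in[0,\rho]^2$, and of a cube of side $\rho$ in the remaining registers. Consider one period of an orbit as in \eqref{outer}, with these initial data in the added registers. The gates containing $b_A$ change $\eta$ by at most $Cl_j^{-1}R\sum|t_iA_i|\le C2^j/R$. The clock gates multiply $|\eta|$ by a bounded factor in total. So for large $n$ these orbits stay within $O(2^{-j})$ of the origin. If $j$ is large, they lie where the cutoff $\chi$ of Lemma~\ref{quasi} equals $1$.

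\subsection{Counting eigenvalues}\label{param}
Put $S=QT$. Choose $\rho$ so that $D=LS/(2\rho^2)$ is a power of two. Then $D\le n\La^{C_j}$, so we can choose a power of two $\e\in[\La^{-C_j},\La^{-2}]$ with $16D\e\le n$. We take $\Gamma$ so large that $\gamma\le\e$, and we put $J=\lfloor\gamma^{-1/4}\rfloor$.

With $\tau=LS/4\pi$ we have
$$e^{iLS\mu}\,e(D2^n(w-1)^2)=e(D2^nw^2)=e(\tau\mu^2/\la).$$
Define $\theta$ by $c_0^S\mathcal R^T=e(-\theta)$. Call $\mu$ \emph{resonant} if $1+\e/2\le\mu/\la\le1+\e$ and $\tau\mu^2/\la\in\theta+\Z$.

Fix a resonant $\mu$. Let $Y=\Pi_{\mathcal Z}\otimes\Pi$. Its trace $\mathsf d$ is at least $\la^pT^{-1}\La^{-C_j}$. Write $\|\cdot\|_2=\mathsf d^{-1/2}\|\cdot\|_{HS}$. We claim that, for $0\le i\le2JS$,
\begin{gather}
\|(1-\chi^w)\cM^iY\|_2\le n^{-40},\qquad\|Y\cM^iY\|_2\le n^{-40}\ \text{ if }S\nmid i,\label{A}\\
\|(\cM^S-1)Y\1_{\cG}\|_2\le\La^C\sqrt\gamma.\label{B}
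\end{gather}

To see this, note that $2JS\le n^2$. Let $\delta_t$ be $C\gamma$ times the number of small steps among $G_1,\dots,G_t$. For $t\le2JT+1$ we have $\delta_t\le J\La^C\gamma\le1$. Put $\Pi_t=\Pi_{\cC_{\delta_t}}$. As in \eqref{hs}, Lemma~\ref{local} shows that $(1-\Pi_t)G_t\Pi_{t-1}$ is $O(n^{-50})$ in the normalized Hilbert--Schmidt norm. Hence $G_t\cdots G_1\Pi$ equals $\Pi_t$ times a contraction, up to $O(tn^{-50})$.

We can therefore apply \eqref{outer} and \eqref{inner} repeatedly, to get
$$M_h^{Qt}Y=\mathcal R^t\Pi_{\mathcal Z}\otimes G_t\cdots G_1\Pi+O(n^{-45}).$$
Lemma~\ref{local}, applied to the next $Q$ iterates of $M_h$, gives the first bound in \eqref{A}. The second follows from \eqref{period} if $Q\nmid i$. If $i=Qt$ with $T\nmid t$, it holds because the outer clock is in a different sector. Finally, $\cL(\1_\cG)$ is negligible by \eqref{mult}. So \eqref{B} follows from Proposition~\ref{chirp} and the resonance condition.

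The operator $Y'=\1_\cG Y\1_\cG$ lies between $0$ and $1$ and has trace at least $\La^{-3}\mathsf d$. Also $\mathsf d^{-1}\tr(Y'-Y'^2)$ is negligible. So at least $\La^{-3}\mathsf d/2$ of its eigenvalues exceed $1/2$. On the span of the corresponding eigenvectors, $u=\1_\cG u$ and $\|Yu\|\ge\|u\|/2$.

An operator with $\|A\|_2\le\delta$ has norm at most $t\delta$ on a subspace of codimension at most $\mathsf d/t^2$. We use this with $t=n^9$ in \eqref{A} and with $t=\La^2$ in \eqref{B}. We obtain a space of vectors $\psi=Yu$, of dimension at least $\La^{-4}\mathsf d$, whose unit vectors satisfy
\begin{gather*}
\|(1-\chi^w)\cM^i\psi\|\le n^{-30},\qquad|\langle\cM^i\psi,\psi\rangle|\le n^{-30}\ \text{ if }S\nmid i,\\
\|\cM^S\psi-\psi\|\le\La^C\sqrt\gamma\le1/(10J).
\end{gather*}
For such a $\psi$ let
$$v=\sum_{i=0}^{2JS}\min(i,2JS-i)\,\cM^i\psi.$$
Group the terms by the residue of $i$ modulo $S$. Different groups are almost orthogonal. In each group the weights add up to $J^2S$, and the vectors $\cM^i\psi$ are within $1/5$ of the first one. Hence $\|v\|\ge\frac12J^2S^{3/2}$. On the other hand, $(1-\cM)v=\sum_{i=1}^{2JS}\pm\cM^i\psi$ has norm at most $3JS^{1/2}$. By Lemma~\ref{quasi}, the map $\psi\mapsto E_\mu v$ is injective and
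$$\|(\Delta+\mu^2)E_\mu v\|\lesssim\frac\mu{JS}\,\|E_\mu v\|.$$
The implied constant depends on the metric, but not on $j$. By the spectral theorem, at least $\La^{-4}\mathsf d$ eigenvalues of $\sqrt{-\Delta_X}$ lie within $O(1/(JS))$ of $\mu$.

There are $\gtrsim\e\la S$ resonant values, separated by $\gtrsim1/S$. So for large $j$ we have found at least $\la^{p+1}/A$ eigenvalues in $(\la,2\la]$, where $A=\La^{C_j}$. They satisfy \eqref{quad} with $J_0=J/\La$. Since $C_j$ does not depend on $\Gamma$, we can choose $\Gamma$ so that $J_0\ge jA^j$ for large $n$. Then $J_0\tau$ is at most $n$ times a power of $\La$ which is independent of $n$, while $\log\la\approx n$. So the second inequality in \eqref{sizes} holds once $n=n_j$ is large enough. This completes the proof of Proposition~\ref{key}. \qed

\section{Further remarks}

The pointwise Weyl formula integrates to \eqref{weyl}. So the power of the logarithm in the uniform pointwise remainder estimate for products in \cite{CG1} is optimal as well.

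Theorem~\ref{count} leaves a factor $(\log\log\la)^{\omega(\la)}$ between the lower bound and the upper bound of \cite{CG1}. We do not know whether the remainder is $o(\la^{d-1}/\log\la)$ on every product. The dimension $d_0$ is determined by the number of registers, and we have not tried to minimize it. Our argument does not address exponents $q<q_c$ or bounds for individual eigenfunctions. It also uses compactly supported functions in an essential way, so it says nothing about the conjecture of \cite{IW} for real analytic metrics.

\end{document}
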